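\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\T}{\mathbb{T}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Ok}{O(\kappa^\infty)}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Instability of the Rankine Vortex under Smooth Perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The circular vortex patch is stable in $L^1$, but simulations have long indicated that small smooth waves on its boundary steepen. We prove that it is nonlinearly unstable in every space $C^{1,\gamma}$, even under perturbations that are small in $C^\infty$. For each $k$ and all small $\varepsilon$, we construct a smooth patch that is $\varepsilon$-close to the disc in $C^k$ and whose curvature takes values above $\varepsilon^{-k}$ and below $-\varepsilon^{-k}$ within a time polynomial in $1/\varepsilon$.
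\end{abstract}

\tableofcontents

\section{Introduction}

We consider the two-dimensional incompressible Euler equation
\[
\partial_t\omega+\nabla^\perp\psi\cdot\nabla\omega=0,\qquad \psi=\frac1{2\pi}\log|\cdot|*\omega,
\]
and its patch solutions $\omega(t)={\bf 1}_{\Omega(t)}$. The unit disc gives a steady patch, the Rankine vortex. Kelvin \cite{Ke} showed that it is linearly stable. Wan and Pulvirenti \cite{WP} proved nonlinear stability in $L^1$; see also \cite{SV}. Many nearby patches keep a regular shape forever, among them the Kirchhoff ellipses, the rotating patches of Burbea \cite{Bu}, and the quasi-periodic patches of Berti, Hassainia and Masmoudi \cite{BHM}. Every smooth boundary stays smooth \cite{Ch,BC}, but with bounds that deteriorate in time. None of this decides whether a boundary that starts smoothly close to the circle has to remain so.

Computations suggest that it does not. Deem and Zabusky \cite{DZ} observed the breaking of waves on a patch, and Dritschel \cite{Dr} found that even very shallow waves steepen and then shed filaments; see also \cite{CT}. Dritschel derived a cubic equation for the steepening stage. It has been studied by Biello and Hunter \cite{BH}, who connected it with the Burgers--Hilbert equation, and more recently in \cite{CDG,DCG,Ca}. The evidence that its solutions become singular is numerical. Rigorous work on small smooth waves has gone in the opposite direction, showing that waves of size $\varepsilon$ on a flat interface stay regular for times of order $\varepsilon^{-2}$ \cite{HI,HMSZ}.

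Elgindi and Jeong \cite{EJ} pointed out that the observed behavior had not been confirmed by a proof, and constructed a spiraling patch that is close to the disc in measure and has corners at its center. Growth of the perimeter for smooth patches was then obtained on long time intervals by Choi and Jeong \cite{CJ}, and for all time by Drivas, Elgindi and Jeong \cite{DEJ} and by Brownfield \cite{Br}. Large growth of the diameter was obtained in \cite{FGL}. In these works the initial patch is close to the disc at best in measure: it already has long arms, corners or extra components. Two other known instabilities concern different situations. Elongated ellipses are unstable because they have growing modes \cite{Lo,GHS}, which the disc does not have. The patch problem is ill-posed in $C^2$ \cite{KL}, but this is an endpoint effect that is absent in $C^{1,\gamma}$ and $C^{2,\gamma}$ for $0<\gamma<1$.

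Here we show that the disc is unstable under smooth perturbations. Fix any $k$ and any $\gamma\in(0,1]$. Our main result, Theorem \ref{thm:main}, gives for all small $\varepsilon$ a smooth patch that is $\varepsilon$-close to the disc in $C^k$ and whose boundary later has $C^{1,\gamma}$ norm at least $\varepsilon^{-k}$. The curvature becomes this large with both signs. Thus no amount of initial smoothness and smallness keeps a patch convex, or keeps its curvature uniformly bounded. The result confirms the steepening stage of the scenario above. We do not prove that the boundary overturns or that its length grows, and the growth is arbitrarily large but finite.

The mechanism is a resonance. In coordinates carried by the boundary particles of any smooth patch, a short wave $f$ on the boundary obeys, to leading order,
\begin{equation}\label{eq:model}
f_t+c(\alpha,t)ff_\alpha=\tfrac12Hf ,
\end{equation}
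where $H$ is the Hilbert transform and $c$ is determined by the underlying patch. Every short wave therefore oscillates with frequency exactly $\frac12$. On the disc $c$ is constant, and the oscillation averages the quadratic term to zero. If $c$ itself contains the frequency $\frac12$, the quadratic term survives, and the averaged equation turns out to be the inviscid Burgers equation. Then even an extremely weak wave steepens.

We produce this frequency by placing a four-lobed wave on an ellipse at distance $\kappa\approx\varepsilon$ from the disc. As seen by a boundary particle, the frequency of this wave is raised above $\frac12$ by the ellipse, by about $\kappa^8/4$. It is lowered by the wave's own nonlinearity, by about five times the square of its amplitude. The two shifts cancel at an amplitude of order $\kappa^4$. We build this resonant wave to all orders in $\kappa$, show that it is stable enough in $L^2$, and add a short wave whose size is an arbitrarily high power of $\kappa$. The slope of the short wave then satisfies a Riccati equation while its $L^2$ norm stays fixed.

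Finite but arbitrarily large growth of norms from small data goes back to \cite{CKSTT}. For quasilinear equations the closest results are those of Maspero and Murgante \cite{MM} and, for water waves with constant vorticity, of Langella, Maspero, Murgante and Terracina \cite{LMMT}. We share with them the idea of letting a few low modes act resonantly on the high ones. There the high modes obey a linear transport equation, and a high Sobolev norm grows while lower ones stay small. Here they obey a nonlinear equation, and the growth reaches every H\"older norm above $C^1$, however strong the norm in which the data are small.

\subsection*{Outline of the paper}

Section \ref{sec:prelim} sets up contour dynamics and computes its first two variations. The resonant wave is constructed in Section \ref{sec:wave}, and its stability in $L^2$ is proved in Section \ref{sec:stab}. The main theorem is stated and proved in Section \ref{sec:growth}.

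\section{Preliminaries}\label{sec:prelim}

\subsection*{Notations and definitions}

\begin{itemize}
\item We identify $\mathbb R^2$ with $\mathbb C$. Curves are parametrized counterclockwise by $\alpha\in\T=\mathbb R/2\pi\mathbb Z$. Inside an integral over $\alpha'\in\T$, a prime denotes evaluation at $\alpha'$, and $\delta g=g(\alpha')-g(\alpha)$. We write $w=e^{i\alpha}$ and $\partial=\partial_\alpha$.

\item For real $r\ge0$, $\|f\|_r$ is the norm of the H\"older space $C^r(\T)$, so that $\|f\|_0$ is the supremum norm. The $L^2$ pairing is $\langle\cdot,\cdot\rangle$. We use the interpolation inequality
\begin{equation}\label{eq:GN}
\|f\|_r\lesssim\|f\|_{L^2}^{\theta}\|f\|_{r_1}^{1-\theta},\qquad 0\le r<r_1,\quad 0\le\theta\le\frac{r_1-r}{r_1+1/2}.
\end{equation}

\item $P_+$ is the projection onto the Fourier modes $n\ge1$, and $H$ is the multiplier $i\operatorname{sgn}n$.

\item For a curve $z$ we set $\nn=-i/\overline{z_\alpha}$ and $\cN(\zeta)=\Im(z_\alpha\bar\zeta)$. The vector $\nn$ is an outer normal, and $z_\alpha\overline{(vz_\alpha+u\nn)}=v|z_\alpha|^2+iu$ for real $u,v$. In particular $\cN(\zeta)$ is the coefficient of $\nn$ in $\zeta$.

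\item The small parameter $\kappa>0$ is always chosen last. Times are at most $\kappa^{-K}$ for a fixed $K$. Implicit constants may depend on fixed parameters, such as $K$ and H\"older exponents, but not on $\kappa$ or $t$. A quantity is $\Ok$ if it is $O(\kappa^n)$ for every $n$.

\item The letter $\Lambda$ stands for $\kappa^{-C}$, where $C$ may change from line to line but is an \emph{absolute} constant, independent of all the fixed parameters.
\end{itemize}

\subsection*{Contour dynamics}

We use the following form of the global regularity theorem \cite{Ch,BC}; see also \cite[Chapter 8]{MB}.

\begin{theoremA}
Let $\Omega_0$ be bounded by a smooth simple closed curve. Then $\partial\Omega(t)$ is a smooth simple closed curve for all $t$. Its parametrization $z(\alpha,t)$ by fluid particles is smooth and solves
\begin{equation}\label{eq:CD}
z_t=V[z]:=-\frac1{2\pi}\int\log|\delta z|\,z_\alpha'\,d\alpha' .
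\end{equation}
The quantities $|\Omega(t)|$, $\frac12\int_{\Omega(t)}|x|^2$ and $\frac12\int_{\Omega(t)}\psi$ are conserved.
\end{theoremA}

The map $V$ commutes with rotations and reparametrizations. Writing $2\log|\delta z|=\log\delta z+\log\delta\bar z$ and integrating by parts gives two more expressions, for $z$ near the circle:
\begin{equation}\label{eq:CD2}
\overline{V[z]}=\frac1{4\pi}\int\frac{\delta\bar z}{\delta z}\,z_\alpha'\,d\alpha',
\qquad
V[z]=\frac i2P_+z-\frac1{4\pi}\int\overline{\log\frac{\delta z}{\delta w}}\;z_\alpha'\,d\alpha' .
\end{equation}
The first lemma is standard; compare \cite{LP}.

\begin{lemma}\label{lem:analytic}
Let $0<\beta<1$ and let $r\ge1$ be an integer. Then $V$ is real analytic from a neighborhood of $w$ in $C^{r+\beta}$ to $C^{r+\beta}$. The map $(X,g)\mapsto(P_+(g\circ X^{-1}))\circ X$ is real analytic from $C^{1+\beta}\times C^\beta$ to $C^\beta$ for $X$ near the identity. Moreover,
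\begin{equation}\label{eq:comm}
\|[P_+,v]\partial g\|_\beta\lesssim\|v\|_{1+\beta}\|g\|_\beta .
\end{equation}
\end{lemma}

\begin{proof}
Put $\mathcal C[z]g=\int(\delta g/\delta z)z_\alpha'\,d\alpha'$. By the Plemelj--Privalov theorem, $\mathcal C[z]$ is bounded on $C^\beta$, uniformly for $z$ near $w$ in $C^{1+\beta}$. The identity $\partial\,\mathcal C[z]g=z_\alpha\mathcal C[z](g_\alpha/z_\alpha)$ gives the corresponding bound in $C^{r+\beta}$. Each value $(\mathcal C[z]g)(\alpha)$ is holomorphic in $z$, so Cauchy's formula shows that $\mathcal C[z]$ is analytic in $z$. Taking $g=\bar z$ gives the first claim, and taking $z=e^{iX}$ and conjugating gives the second. The derivative of the second map at the identity, in the direction $v$, is $-[P_+,v]\partial g$.
\end{proof}

The next lemma is the source of \eqref{eq:model}. We call an operator \emph{smoothing} if it has a smooth kernel.

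\begin{lemma}\label{lem:var}
Let $z(\alpha,t)$ be a smooth family of curves near the circle, let $\varrho=V[z]-z_t$, and let $f$ be real. Then
\begin{equation}\label{eq:first}
DV[z](f\nn)-f\nn_t=(cf+\cS f)\,z_\alpha+(Lf)\,\nn+\frac{i\varrho_\alpha}{|z_\alpha|^2}f,
\end{equation}
where
\begin{equation}\label{eq:cL}
c=\frac{\frac12-2\Im(z_{\alpha t}/z_\alpha)}{|z_\alpha|^2},\qquad
Lf=-\frac1{2\pi}\,\partial\!\int\log|\delta z|\,f'\,d\alpha'=\frac12Hf+\cK f,
\end{equation}
and $\cS$, $\cK$ are smoothing. Furthermore, for $0<\beta<1$,
\begin{equation}\label{eq:second}
\big\|\cN\big(D^2V[z](f\nn,f\nn)\big)\big\|_{1+\beta}\lesssim\|f\|_\beta\|f\|_{1+\beta}.
\end{equation}
All bounds are uniform when $z$ is bounded in $C^\infty$.
\end{lemma}

\begin{proof}
Differentiating the first formula in \eqref{eq:CD2} and integrating by parts,
\[
\overline{DV[z]\zeta}=\frac1{4\pi}\int\frac{\delta\bar\zeta\,z_\alpha'-\delta\zeta\,\bar z_\alpha'}{\delta z}\,d\alpha'
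=\frac i{2\pi}\,\mathrm{p.v.}\!\int\frac{\cN(\zeta)'}{\delta z}\,d\alpha'-\frac i4\bar\zeta+I\zeta,
\]
where $I=\frac1{4\pi}\mathrm{p.v.}\int\bar z_\alpha'/\delta z\,d\alpha'$. The choice $\zeta=z_\alpha$ gives $Iz_\alpha=\partial\overline{V}+\frac i4\bar z_\alpha$. The choice $\zeta=f\nn$ then gives
\[
z_\alpha\overline{DV[z](f\nn)}=\frac i{2\pi}\,\mathrm{p.v.}\!\int\frac{z_\alpha}{\delta z}f'\,d\alpha'+\Big(\frac12-i\,\overline{\partial V/z_\alpha}\Big)f .
\]
Also $z_\alpha\bar\nn_t=-iz_{\alpha t}/z_\alpha$. Since $\Re(z_\alpha/\delta z)=-\partial\log|\delta z|$ and $\Im(z_\alpha/\delta z)$ is smooth, \eqref{eq:first} follows. The splitting of $L$ comes from $\log|\delta z|=\log|\delta w|+\log|\delta z/\delta w|$.

For \eqref{eq:second}, put $\zeta=f\nn$ and $q=\delta\zeta/\delta z$. By \eqref{eq:CD}, the quadratic term of $V[z+\zeta]$ is
\[
-\frac1{2\pi}\int\Big(\Re q\;\zeta_\alpha'-\frac12\Re(q^2)\,z_\alpha'\Big)d\alpha' .
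\]
We have $\Re q=f'\Re(\nn'/\delta z)-f\Re(\nn/\delta z)$, and both kernels are smooth because $\nn$ is normal. In the first term we can therefore remove the derivative from $f$ by integrating by parts. In the second term, applying $\cN$ produces the factor $\Im(z_\alpha\bar z_\alpha')$, which vanishes on the diagonal. Hence the normal component has the form $\sum_{j=0}^2f^{2-j}T_j(f^j)$, where each $T_j$ is a smooth function times $H$ plus a smoothing operator. The product rule in H\"older spaces gives \eqref{eq:second}.
\end{proof}

For real $v$ we have $DV[z](vz_\alpha)=v\,\partial V[z]$. So if $z$ solves \eqref{eq:CD} and $\zeta_t=DV[z]\zeta$, then $f=\cN(\zeta)$ solves $f_t=Lf$.

\begin{example}
For an ellipse $z=e^{i(\alpha+\rho t)}(R+\kappa e^{-i(2\alpha+\phi(t))})$ we have
\[
\log|\delta z/\delta w|=\log R-\sum_{n\ge1}\frac{(\kappa/R)^n}{n}\cos n(\alpha+\alpha'+\phi).
\]
In terms of Fourier coefficients, $f_t=Lf$ becomes Love's system \cite{Lo}
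\begin{equation}\label{eq:Love}
\frac{d}{dt}\hat f_n=\frac i2\Big(\hat f_n+(\kappa/R)^ne^{in\phi}\,\overline{\hat f_n}\Big),\qquad n\ge1 .
\end{equation}
\end{example}

\section{A resonant wave near the disc}\label{sec:wave}

In this section we construct an approximate solution whose coefficient $c$ contains the frequency $\frac12$. It is a function of the two phases
\begin{equation}\label{eq:phases}
y=2\alpha+\Delta t,\qquad s=(\tfrac12-2\Delta)t,\qquad\text{so that}\qquad 2y+s=4\alpha+\tfrac t2 .
\end{equation}

\begin{proposition}\label{prop:wave}
There are a function $F$, smooth in $(y,s,\kappa)\in\T^2\times[0,\kappa_0]$, and real numbers $\rho,\Delta$, smooth in $\kappa$, such that $z_*=e^{i(\alpha+\rho t)}F(y,s)$ has the following properties. All errors are measured in every $C^r$.
\begin{enumerate}
\item[(i)] $V[z_*]-\partial_tz_*=\Ok$.
\item[(ii)] $F=\sqrt{1+\kappa^2}+\kappa e^{-i(y+s)}+O(\kappa^3)$ and $\Delta=\frac12\kappa^2+O(\kappa^3)$.
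\item[(iii)] The coefficient $c$ in \eqref{eq:cL} is a function of $(y,s)$. Its Fourier coefficient at $e^{i(2y+s)}$ is $be^{i\theta_0}$, with $\theta_0$ real and $b=\frac{\sqrt5}2\kappa^4+O(\kappa^5)$.
\item[(iv)] There are linear combinations $e_1,e_2$ of $\cN(iz_*)$ and $\cN(V[z_*])$, with constant coefficients of size $O(\kappa^{-4})$, such that $e_1=\sin(y+s)+O(\kappa)$ and $e_2=\sin(2y+s)+O(\kappa)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work with formal power series and sum them by Borel's lemma in Step 5. No convergence is needed.

\medskip
\noindent\textbf{Step 1: conformal parametrization.}
In this proof $w=e^{i\vartheta}$, where $\vartheta$ is not a particle label. Write the boundary as
\[
z=e^{it/2}(Rw+g),\qquad g=\sum_{j\ge1\text{ odd}}g_j(t)w^{-j},\qquad R=\Big(1+\sum j|g_j|^2\Big)^{1/2},
\]
so that the area is $\pi$. We need $z_t+\nu z_\vartheta=V[z]$ for a real function $\nu=\sum\nu_nw^n$. Particles then move according to $\dot\vartheta=\nu$. Define $G_{nl}$ by
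\[
\sum_{n,l\ge1}G_{nl}w^{-n}w'^{-l}=-\log\Big(1-\frac1R\sum_{n,l\ge1}g_{n+l-1}w^{-n}w'^{-l}\Big).
\]
By the second formula in \eqref{eq:CD2}, the equation is
\[
\dot Rw+\dot g+\frac i2g+\nu\,(iRw+g_\vartheta)=-\frac i2\sum_{n,l\ge1}l\,\overline{G_{nl}}\,g_l\,w^n .
\]
The coefficients of $w^{n+1}$ and $w^{-j}$ give
\begin{align}
R\nu_n&=-\frac12\sum_ll\,\overline{G_{n+1,l}}\,g_l+\sum_ll\,g_l\,\nu_{n+1+l},\qquad n\ge0,\label{eq:nu}\\
\dot g_j&=-\frac i2g_j-iR\,\overline{\nu_{j+1}}+i\sum_ll\,g_l\,\nu_{l-j}.\label{eq:g}
\end{align}
For $n=0$ we take the real part of the right side of \eqref{eq:nu}. The one real equation omitted in this way is conservation of area, which holds by the choice of $R$. Equation \eqref{eq:nu} determines $\nu$ order by order in $g,\bar g$. Only even modes occur, and
\begin{equation}\label{eq:nu2}
\nu=-\frac12\sum_{q,l}\min(q,l)\,g_q\bar g_l\,w^{l-q}+O(g^3).
\end{equation}
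Thus \eqref{eq:g} is a closed system with purely imaginary coefficients. By rotation invariance, a monomial $\prod g_p\prod\bar g_l$ occurs in the $j$-th equation only if $\sum(p+1)-\sum(l+1)=j+1$.

\medskip
\noindent\textbf{Step 2: normal form.}
Call a monomial resonant if it has exactly one more factor $g$ than $\bar g$. All linear frequencies equal $\frac12$. The Poincar\'e--Dulac procedure therefore removes every other monomial, by a formal change of variables with real coefficients that commutes with rotations. Each of its homogeneous parts maps finitely supported sequences to finitely supported sequences. If only $g_1$ is nonzero, then $\nu$ is constant and the other $g_j$ stay zero; these are the Kirchhoff ellipses. On this set there is nothing to remove, so the change of variables is the identity there.

We need the cubic term. The quadratic term of \eqref{eq:g} is $\frac i2Q_j(g,g)$, where $Q_j(g,\tilde g)=\sum_ll\,g_{l+j+1}\overline{\tilde g_l}$. It is removed by the substitution $g\to g+Q(g,g)$. After this, the resonant cubic terms are
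\[
\frac i2\sum_{p+q=l+j}\Big[\frac l2\min(p,q,j+1,l-1)+q\,(p-j-1)_+-p\min(q,l)\Big]g_pg_q\bar g_l .
\]
They come, in order, from the quadratic part of $G_{j+2,l}$, from $Q_j(g,Q(g,g))$, and from the last sum in \eqref{eq:g}. After symmetrization in $p,q$, the bracket equals $-\frac12(j+1)\min(p,q,l,j)$. To check this, take $p\ge q$ and treat the cases $j<q$, $q\le j<p$ and $p\le j$, in which the first minimum is $j+1$, $q$ and $l-1$ respectively.

Let $A_m$ be the new variable corresponding to $g_{2m-1}$. We obtain $\dot A_m=-\frac i2A_m-iZ_m(A)$, where $Z$ is resonant, has real coefficients, and
\begin{equation}\label{eq:Z}
Z_m=\frac m2\sum_{p+q=l+m}\big(2\min(p,q,l,m)-1\big)A_pA_q\bar A_l+O(A^5).
\end{equation}
The cubic part is the filamentation equation of \cite{Dr,BH,CDG}, restricted to 2-fold symmetric patches.

\medskip
\noindent\textbf{Step 3: a family with two parameters.}
With a second parameter $\eta$, we look for
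\[
A_m=\kappa\,\eta^{m-1}r_m\,e^{-i(s+m\kappa^2\mu t)},\qquad s=(\tfrac12+\kappa^2\lambda)t,\qquad r_1=r_2=1,
\]
where $\lambda,\mu,r_3,r_4,\dots$ are real. A monomial of $Z_m$ with conjugated indices $l_1,\dots,l_n$ carries the factor $\kappa^{2n+1}\eta^{m-1+2\sum(l_i-1)}$. The equations therefore read
\[
(\lambda+m\mu)r_m=\frac m2\sum_{p+q=m+1}r_pr_q+\cdots,
\]
where the dots are a series in $\kappa^2,\eta^2$ without constant term. Each of its coefficients is a polynomial in finitely many $r_p$.

At $\kappa=\eta=0$, the equations $m=1,2$ give $\lambda=-1$ and $\mu=\frac32$. For $m\ge3$ we get $(m-2)r_m=m\sum r_pr_q$, summed over $p,q\ge2$ with $p+q=m+1$. In particular $r_3=3$. The linearization of this system is triangular with invertible diagonal, so there is a unique solution in power series of $\kappa^2,\eta^2$. At $\kappa=0$ and modulo $\eta^4$, \eqref{eq:Z} gives $\lambda+\mu=\frac12+\eta^2$ and $\lambda+2\mu=2+(3+2r_3)\eta^2$. Hence
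\begin{equation}\label{eq:lm}
\lambda=-1-7\eta^2+O(\eta^4),\qquad\mu=\tfrac32+8\eta^2+O(\eta^4)\qquad\text{at }\kappa=0 .
\end{equation}

Put $x=2\vartheta+\kappa^2\mu t$. Then $\Phi=R+g/w$ and $\nu$ are power series in $\kappa,\eta$ whose coefficients are trigonometric polynomials in $(x,s)$, and
\begin{equation}\label{eq:Phi}
\Phi=\sqrt{1+\kappa^2}+\kappa e^{-i(x+s)}+\kappa\eta\big(e^{-i(2x+s)}+O(\kappa)+O(\eta)\big).
\end{equation}

\medskip
\noindent\textbf{Step 4: particle labels.}
Particles obey $\dot x=\kappa^2W(x,s)$ with $W=\mu+2\nu/\kappa^2$. At $\eta=0$, $W$ is constant. At $\kappa=0$ it does not depend on $s$, and \eqref{eq:nu2} and \eqref{eq:lm} give
\[
W=\tfrac12-2\eta\cos x+\eta^2(5-6\cos2x)+O(\eta^3).
\]
We look for $x=y+h(y,s)$, with $y=2\alpha+\Delta t$ and $\Delta=\kappa^2d$. Write $h=h_0(y)+\kappa^2h_1(y,s)$, where $h_0$ has mean zero in $y$ and $h_1$ has mean zero in $s$. The equation is
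\[
(\tfrac12+\kappa^2\lambda)\,\partial_sh_1+d\,(1+\partial_yh)=W(y+h,s).
\]
At $\kappa=\eta=0$ it is solved by $d=\frac12$ and $h_0=h_1=0$. The linearization there is $(h_1,h_0,d)\mapsto\frac12\partial_sh_1+\frac12\partial_yh_0+d$, a bijection onto the trigonometric polynomials. So there is a unique formal solution.

Changing the sign of $\eta$ amounts to shifting $(x,s)$ by $(\pi,\pi)$, so $d$ is even in $\eta$. At $\eta=0$ we have $h=0$. At $\kappa=0$, $1/d$ is the mean of $1/W$, and
\begin{equation}\label{eq:dh}
d=\tfrac12+\eta^2+O(\eta^4),\qquad h=-4\eta\sin y+O(\eta^2)\qquad\text{at }\kappa=0 .
\end{equation}
We now have a formal solution of \eqref{eq:CD}:
\[
z=e^{i(\alpha+\rho t)}F,\qquad F=e^{ih/2}\Phi(y+h,s),\qquad\rho=\tfrac12+\tfrac12(\Delta-\kappa^2\mu).
\]

\medskip
\noindent\textbf{Step 5: tuning.}
At fixed $\alpha$, the phase $2y+s$ has frequency $\frac12+\kappa^2D$, where $D=\lambda+2d$ is even in $\eta$. By \eqref{eq:lm} and \eqref{eq:dh},
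\[
D(0,\eta)=-5\eta^2+O(\eta^4).
\]
To find $D(\kappa,0)$, differentiate the solution in $\eta$ at $\eta=0$. The frequencies are even in $\eta$, and a variation of $h$ is tangential. So $f=\cN(\partial_\eta z)$ is a function of $(y,s)$, equal to $\kappa\cos(2y+s)+O(\kappa^2)$ by \eqref{eq:Phi}. It solves \eqref{eq:Love} with $\phi=\Delta t+s$. Therefore $q=e^{-2i\phi}\hat f_4$ satisfies
\[
\ddot q=-\big[(2\dot\phi-\tfrac12)^2-\tfrac14(\kappa/R)^8\big]q .
\]
Now $q$ is a series in powers of $e^{is}$, and its coefficient of $e^{-is}$ is $\frac\kappa2+O(\kappa^2)\ne0$. The bracket must therefore equal $\dot s^2$. Since $2\dot\phi-\frac12=\dot s+\kappa^2D$, we get $\kappa^2D(2\dot s+\kappa^2D)=\frac14(\kappa/R)^8$ at $\eta=0$. Altogether,
\[
D=\tfrac14\kappa^6\big(1+O(\kappa)\big)-5\eta^2\big(1+O(\kappa)+O(\eta^2)\big).
\]
Hence $D=0$ has a real formal solution $\eta=\kappa^3/\sqrt{20}+O(\kappa^4)$. Substitute it, choose smooth $F,\rho,\Delta$ with the resulting Taylor series in $\kappa$, and define $s$ by \eqref{eq:phases}. Up to the factor $e^{i(\alpha+\rho t)}$, the residual in (i) is a smooth function of $(y,s,\kappa)$ whose Taylor series in $\kappa$ vanishes. This proves (i). Property (ii) holds because $\eta=O(\kappa^3)$.

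\medskip
\noindent\textbf{Step 6: properties (iii) and (iv).}
Return to the two-parameter series. At $\eta=0$, $c$ depends only on $y+s$. At $\kappa=0$, it depends only on $y$. Its coefficient at $e^{i(2y+s)}$ is thus divisible by $\kappa\eta$, and it suffices to compute modulo $\kappa^2$ and $\eta^2$. Put $Y=\kappa e^{-i(x+s)}+3\kappa\eta e^{-i(2x+s)}$. To this accuracy $h$ is independent of $t$, and
\[
z_\alpha=ie^{i(\alpha+\rho t+h/2)}(1+h_y)(1-Y),\qquad
\Im\frac{z_{\alpha t}}{z_\alpha}=\frac{1+\Re Y}2,\qquad
c=-\frac{1+4\Re Y}{2(1+h_y)^2}.
\]
By \eqref{eq:dh}, the part of $c$ proportional to $e^{is}$ is
\[
-(1+8\eta\cos y)\big(\kappa e^{i(y+s)}(1-4i\eta\sin y)+3\kappa\eta e^{i(2y+s)}\big).
\]
Its coefficient at $e^{i(2y+s)}$ is $-(4-2+3)\kappa\eta=-5\kappa\eta$. This proves (iii).

Let $e_y$ and $e_s$ be the images under $\cN$ of $e^{i(\alpha+\rho t)}F_y$ and $e^{i(\alpha+\rho t)}F_s$. Then $\cN(iz)=-2e_y$ and $\cN(z_t)=(\Delta-2\rho)e_y+\dot s\,e_s$. Derivatives falling on $h$ give tangential vectors, so \eqref{eq:Phi} yields
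\[
e_s=-\kappa\sin(y+s)+O(\kappa^2),\qquad e_y-e_s=-\kappa\eta\sin(2y+s)+O(\kappa^2\eta).
\]
Dividing by $-\kappa$ and $-\kappa\eta$, and using (i), we obtain (iv).
\end{proof}

\section{Stability of the resonant wave in \texorpdfstring{$L^2$}{L2}}\label{sec:stab}

From now on $c,L,\cK,\cS,\nn,\cN,\varrho$ refer to $z_*$. Let $\Omega_*(t)$ be the domain enclosed by $z_*$, and let $\psi_*$ be its stream function. Near the curve we use coordinates
\[
\Gamma(\alpha,\xi,t)=z_*+\big(\xi+O(\xi^2)\big)\nn,\qquad|\xi|\le\xi_0,
\]
where the real factor in front of $\nn$ is fixed by requiring the area element to be $d\alpha\,d\xi$. The map $\Gamma$ is smooth, uniformly in $\kappa$ and $t$. We consider exact 2-fold symmetric patches $\Omega(t)$ whose boundary is a graph $\xi=f(\alpha,t)$. The function $f$ is then $\pi$-periodic, and all linear equations below are restricted to $\pi$-periodic functions.

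Let $\Pi$ be the projection onto the modes $e^{2im\alpha}$ with $1\le|m|\le1/\kappa$. The kernel of $\cK$ is uniformly smooth and $\cK f$ has mean zero. Hence $(1-\Pi)\cK=\Ok$ as a map from $L^2$ to any $C^r$, and the same holds for $\cK(1-\Pi)$ on functions of mean zero.

Since $L$ is $\partial$ composed with a symmetric operator, the equation $\dot g=\Pi Lg$ preserves the symplectic form $\langle g_1,\partial^{-1}g_2\rangle$ on the range of $\Pi$. By invariance under rotations and time translations, $e_1$ and $e_2$ solve $f_t=Lf$ up to $\Ok$. We set
\[
\ell(g)=\big(\langle g,\partial^{-1}e_1\rangle,\ \langle g,\partial^{-1}e_2\rangle\big).
\]
These time-dependent functionals are combinations of the linearized moment of inertia and energy, because
\begin{equation}\label{eq:potentials}
\cN(iz_*)=-\partial\big(\tfrac12|z_*|^2\big),\qquad\cN(V[z_*])=-\partial\big(\psi_*(z_*)\big).
\end{equation}
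Conservation of the moment of inertia gives $\langle|z_*|^2,\cN(V[z_*])\rangle=0$, and so $\ell(e_1)=\ell(e_2)=0$.

\begin{lemma}\label{lem:linear}
If $g=\Pi g$ solves $\dot g=\Pi Lg+r$ on $[t_0,t_1]$, then
\begin{equation}\label{eq:linear}
\|g(t_1)\|_{L^2}\lesssim\kappa^{-1}\Big(\|g(t_0)\|_{L^2}+\int_{t_0}^{t_1}\|r\|_{L^2}\,dt+(t_1-t_0)\sup_{[t_0,t_1]}|\ell(g)|\Big).
\end{equation}
For $0\le t_1-t_0\le\kappa^{-9}$, the propagator $U(t_1,t_0)$ of $f_t=Lf$ satisfies
\begin{equation}\label{eq:U}
\big\|U-e^{(t_1-t_0)H/2}\big\|_{L^2\to C^3}\lesssim\Lambda,\qquad
\big\|(1-\Pi)\big(U-e^{(t_1-t_0)H/2}\big)\big\|_{L^2\to C^3}=\Ok .
\end{equation}
\end{lemma}

\begin{proof}
Write $g=\Re\sum_{1\le m\le1/\kappa}q_m(t)e^{i(my+s)}$. In these variables the homogeneous system is periodic, with period $T_0=2\pi/\dot s$. By Proposition \ref{prop:wave}(ii) and \eqref{eq:Love}, it is
\begin{equation}\label{eq:q}
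\dot q_1=\tfrac i2\kappa^2(q_1+\bar q_1),\qquad\dot q_m=-i(m-2)\Delta\,q_m\quad(m\ge2),
\end{equation}
up to an operator of norm $O(\kappa^3)$ on $\ell^2$. Its monodromy $\cM$ is real and symplectic, and differs by $O(\kappa^3)$ from the monodromy of \eqref{eq:q}.

The latter has a four-dimensional block, $m=1,2$, equal to the identity plus a matrix of size $O(\kappa^2)$ whose square is zero. The rest is unitary, with simple eigenvalues $e^{\pm iT_0(m-2)\Delta}$, $m\ge3$. These lie at distance $\gtrsim\kappa^2$ from each other and from $1$. On circles of radius a small multiple of $\kappa^2$ around the eigenvalues, the resolvent is $O(\kappa^{-2})$. The corresponding spectral projections of $\cM$ thus differ from the unperturbed ones by $O(\kappa)$, and the simple eigenvalues move by $O(\kappa^3)$. They stay on the unit circle, since the spectrum of $\cM$ is invariant under reflection in that circle.

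Let $P_0$ be the projection of rank four and put $P_1=1-P_0$. There are $O(\kappa^{-1})$ simple eigenvalues, so
\[
\|\cM^nP_1\|\lesssim\kappa^{-1}\quad\text{for all }n,\qquad\|(\cM-1)^{-1}P_1\|\lesssim\kappa^{-3}.
\]
At $t=0$ we have $\cM\Pi e_j=\Pi e_j+\Ok$, and hence $\ell\cM=\ell+\Ok$. It follows that $P_1\Pi e_j$ and $\ell P_1$ are $\Ok$. The vectors $P_0\Pi e_1$, $P_0\Pi e_2$, $P_0\cos y$, $P_0\cos2y$ form a uniformly nondegenerate basis of the range of $P_0$. On the first two, both $\cM-1$ and $\ell$ are $\Ok$. On the span of the last two, $\ell$ is uniformly invertible. Consequently
\[
\cM=(\cM P_1+P_0)+J\ell+\Ok
\]
for a bounded linear map $J$. The powers of $\cM P_1+P_0$ are $O(\kappa^{-1})$, so the discrete Duhamel formula gives \eqref{eq:linear}.

Now let $f_t=Lf$. The mean of $f$ is constant, and $(1-\Pi)f$ evolves by $\frac12H$ up to $\Ok\|f\|_{L^2}$. The function $g=\Pi f$ solves the equation above with $\|r\|_{L^2}\lesssim|\int f|+\Ok\|f\|_{L^2}$, and $|\frac d{dt}\ell(g)|$ obeys the same bound. Thus \eqref{eq:linear} gives $\|U\|_{L^2\to L^2}\lesssim\Lambda$. Both estimates in \eqref{eq:U} now follow from
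\[
U(t_1,t_0)-e^{(t_1-t_0)H/2}=\int_{t_0}^{t_1}e^{(t_1-t)H/2}\,\cK(t)\,U(t,t_0)\,dt.\qedhere
\]
\end{proof}

The nonlinear estimate below involves no derivative of $f$. This is what allows us to use it while the slope grows.

\begin{proposition}\label{prop:L2}
Let $f(\alpha,0)=a\cos N\alpha$, with $N>2/\kappa$ even. Suppose that on $[0,T]$ the boundary is a graph, with $\|f\|_0\le\kappa$ and $\|f\|_{L^2}\le4a$. Put $\Theta=\|f\|_0\log(1/\|f\|_0)$. Then
\[
\Big|\|f(T)\|_{L^2}^2-\pi a^2\Big|\lesssim\Lambda a^2\Big(aT+\int_0^T\Theta\,dt\Big)+\Ok .
\]
\end{proposition}

\begin{proof}
\textit{Conserved quantities.} The three quantities in Theorem A are constant for $\Omega(t)$, and constant up to $\Ok$ for $\Omega_*(t)$. Their values for the two domains differ by
\[
\int f,\qquad\langle\tfrac12|z_*|^2,f\rangle+O(\|f\|_{L^2}^2),\qquad\langle\psi_*(z_*),f\rangle+O(\|f\|_{L^2}^2).
\]
By \eqref{eq:potentials} and Proposition \ref{prop:wave}(iv), the function $g=\Pi f$ satisfies
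\begin{equation}\label{eq:cons}
g(0)=0,\qquad\int f=\Ok,\qquad|\ell(g)|\lesssim\kappa^{-4}a^2+\Ok .
\end{equation}

\textit{The velocity.} Write $\nabla^\perp\psi-\Gamma_t=v\Gamma_\alpha+u\Gamma_\xi$. The field $(v,u)$ is divergence free, and $f_t=u-vf_\alpha$ on the graph. Therefore
\begin{equation}\label{eq:kin}
f_t=u(\alpha,0)-\partial\int_0^fv\,d\xi,\qquad\frac12\frac d{dt}\|f\|_{L^2}^2=\int\!\!\int_0^fu\,d\xi\,d\alpha .
\end{equation}
Split $(v,u)=(v_*,u_*)+(\tilde v,\tilde u)$, where the first part comes from $\nabla^\perp\psi_*-\Gamma_t$. That part is continuous, uniformly smooth up to $\xi=0$ from each side, and $\Ok$ on $\xi=0$. As it is divergence free, $v_*=O(|\xi|)+\Ok$ and $u_*=O(\xi^2)+\Ok$. The second part is induced by a bounded vorticity in the strip $|\xi|\le\|f\|_0$, so it is $O(\Theta)$. Explicitly,
\[
\tilde u(\alpha,\xi)=-\frac1{2\pi}\,\partial_\alpha\!\int\!\!\int_0^{f(\alpha')}G\,d\xi'\,d\alpha',\qquad G=\log|\Gamma(\alpha,\xi)-\Gamma(\alpha',\xi')| .
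\]

\textit{Low modes.} Test the first identity in \eqref{eq:kin} against $\chi\in H^3$. At $\xi=0$, the single layer potential $\int\chi_\alpha G\,d\alpha$ is Lipschitz in $\xi'$, with constant $\lesssim\|\chi\|_2$. Replacing $\xi'$ by $0$ in $G$ therefore costs $O(\|\chi\|_2\|f\|_{L^2}^2)$, and turns $\tilde u(\alpha,0)$ into $Lf$. Also $\int_0^fv\,d\xi$ has $L^1$ norm $O(a\Theta)+\Ok$. Hence $\|f_t-Lf\|_{H^{-3}}\lesssim a\Theta+\Ok$, and
\begin{equation}\label{eq:low}
\dot g=\Pi Lg+r,\qquad\|r\|_{L^2}\lesssim\kappa^{-3}a\Theta+\Ok .
\end{equation}
By \eqref{eq:linear} and \eqref{eq:cons}, $\|g(T)\|_{L^2}\lesssim\Lambda a(aT+\int_0^T\Theta)+\Ok$. We also have $\|g\|_{L^2}\le4a$.

\textit{High modes.} In the second identity of \eqref{eq:kin}, $u_*$ contributes $O(a^2\Theta)+\Ok$. The contribution of $\tilde u$ is a double integral, which we symmetrize as in \cite{De}. This replaces $\partial_\alpha G$ by $\frac12(\partial_\alpha+\partial_{\alpha'})G$. The new kernel is bounded, and its derivatives in $\xi,\xi'$ are $O(|\alpha-\alpha'|^{-1})$. Setting $\xi=\xi'=0$ in it gives $\langle Lf,f\rangle$, with an error bounded by a multiple of
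\[
\int\!\!\int|f(\alpha)||f(\alpha')|\min\Big(1,\frac{\|f\|_0}{|\alpha-\alpha'|}\Big)d\alpha\,d\alpha'\lesssim a^2\Theta .
\]
Since $H$ is skew, $\langle Lf,f\rangle=\langle\cK f,f\rangle=\langle Lg,g\rangle+\Ok$. Together with \eqref{eq:low}, this gives
\[
\Big|\frac d{dt}\big(\|f\|_{L^2}^2-\|g\|_{L^2}^2\big)\Big|\lesssim\kappa^{-3}a^2\Theta+\Ok .
\]
Integrating in time and using the two bounds on $g(T)$ completes the proof.
\end{proof}

\section{Steepening and growth of curvature}\label{sec:growth}

We can now state the main result.

\begin{theorem}\label{thm:main}
Let $k\ge2$ be an integer and let $0<\gamma\le1$. There are $K,\varepsilon_0>0$ such that the following holds for every $0<\varepsilon<\varepsilon_0$. There is a 2-fold symmetric patch
\[
\Omega_0=\{r<1+h(\theta)\},\qquad h\in C^\infty(\T),\qquad\|h\|_{C^k}\le\varepsilon,
\]
and there are times $0<T_+,T_-\le\varepsilon^{-K}$ and arcs $I_\pm\subset\partial\Omega(T_\pm)$ of length $|I_\pm|\le1$, such that the angle of the tangent increases along $I_+$ by at least $\varepsilon^{-k}|I_+|^\gamma$ and decreases along $I_-$ by at least $\varepsilon^{-k}|I_-|^\gamma$.

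In particular, the tangent angle has $C^\gamma$ seminorm at least $\varepsilon^{-k}$ at these times. The curvature is at least $\varepsilon^{-k}$ somewhere on $\partial\Omega(T_+)$, and at most $-\varepsilon^{-k}$ somewhere on $\partial\Omega(T_-)$.
\end{theorem}

\begin{remark}
We note one consequence and one limitation.
\begin{itemize}
\item Take $\gamma=1/k$ and let $k\to\infty$. This gives convex patches converging to the disc in $C^\infty$ whose solutions lose convexity and are not uniformly bounded in any $C^{1,\gamma}$.
\item Up to the times $T_\pm$, our solutions stay $O(\varepsilon)$-close to the disc in $C^1$. The proof stops while the slope of the short wave is still below a fixed power of $\varepsilon$. For larger slopes the cubic terms compete with the resonant ones, and following the wave until it overturns would need a further argument.
\end{itemize}
\end{remark}

The proof rests on a Riccati equation for one component of the slope. With $b$ and $\theta_0$ from Proposition \ref{prop:wave}(iii), put
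\[
E=e^{-i(4\alpha+\theta_0)},\qquad\Pi^+=P_+(1-\Pi),\qquad m[f]=2\Re\big(E\,\Pi^+f_\alpha\big),\qquad\tau=4\pi\lfloor\kappa^{-8}\rfloor .
\]
Note that $b\tau\approx\kappa^{-4}$. The function $E\,\Pi^+f_\alpha$ has only positive frequencies, so $\Pi^+f_\alpha=\bar EP_+m[f]$. Hence, for $0<\beta<1$,
\begin{equation}\label{eq:equiv}
\|f\|_{1+\beta}\lesssim\|m[f]\|_\beta+\Lambda\|f\|_{L^2},\qquad\|m[f]\|_\beta\lesssim\|f\|_{1+\beta}+\Lambda\|f\|_{L^2}.
\end{equation}

\begin{lemma}\label{lem:step}
Let $C_0$ be a sufficiently large absolute constant and let $0<\beta<1$. Suppose that $\partial\Omega(t_0)$ is the graph of a smooth function $f^0$ with $\|f^0\|_{1+\beta}\lesssim\kappa^{C_0}$. Then the boundary remains a graph on $[t_0,t_0+\tau]$. Let $X(\alpha,t)$ be the first coordinate of the boundary particle that starts at $(\alpha,f^0(\alpha))$. Up to errors $\Ok$,
\begin{align}
\|f(t)\|_{1+\beta}+\|X(t)-\mathrm{id}\|_{1+\beta}&\lesssim\Lambda\|f^0\|_{1+\beta},\label{eq:size}\\
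\|(f_\alpha\circ X)(t_0+2\pi)+f^0_\alpha\|_\beta&\lesssim\Lambda\|f^0\|_{1+\beta}^2+\Lambda\|f^0\|_{L^2}.\label{eq:flip}
\end{align}
If moreover $t_0\in4\pi\mathbb Z$, then, again up to $\Ok$,
\begin{equation}\label{eq:Riccati}
\big\|(m[f]\circ X)(t_0+\tau)-m[f^0]+b\tau\,m[f^0]^2\big\|_0\lesssim\kappa^{-2}\|f^0\|_{1+\beta}^2+\Lambda\|f^0\|_\beta\|f^0\|_{1+\beta}.
\end{equation}
\end{lemma}

\begin{proof}
\textit{Expansion of the flow.} Write the particles as $z=\Gamma(X,\Xi,t)$, so that $\Xi=f\circ X$. By Lemma \ref{lem:analytic}, \eqref{eq:CD} is an ordinary differential equation for $(X-\mathrm{id},\Xi)$ in $C^{1+\beta}\times C^{1+\beta}$. Its right side is smooth on a fixed ball, uniformly in $t$ and $\kappa$. Subtract from $V[z]$ the term $\varrho+i\Xi\varrho_\alpha/|\partial z_*|^2$, with coefficients evaluated at $X$; this term is $\Ok$. The modified equation has the equilibrium $(\mathrm{id},0)$. By \eqref{eq:first}, its linearization there is
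\[
\dot\Xi=L\Xi,\qquad\dot X=(c+\cS)\Xi .
\]
By \eqref{eq:U}, the propagator of this system has norm $\lesssim\Lambda$ on intervals of length $\tau$.

For $C_0$ large, Duhamel's formula and a continuity argument show that both equations have solutions on $[t_0,t_0+\tau]$, that they differ by $\Ok$, and that \eqref{eq:size} holds. In particular $X$ is a diffeomorphism. We may thus work with the modified equation. Iterating Duhamel's formula, its solution equals its Taylor polynomial in $f^0$ of degree $n=1$ or $2$, up to $O(\Lambda\|f^0\|_{1+\beta}^{n+1})$. We have $f_\alpha\circ X=\Xi_\alpha/X_\alpha$, and $e^{\pi H}=-1$ on functions of mean zero. So the case $n=1$ and \eqref{eq:U} give \eqref{eq:flip}.

By Lemma \ref{lem:analytic}, $m[f]\circ X$ is a smooth function of $(X,\Xi)$ with values in $C^0$. Its first three derivatives are $\lesssim\Lambda$, the loss coming from $\Pi$. Call a term \emph{admissible} if its supremum is bounded by the right side of \eqref{eq:Riccati} plus $\Ok$. The cubic Taylor remainder is admissible if $C_0$ is large. Put $t_1=t_0+\tau\in4\pi\mathbb Z$. By \eqref{eq:U},
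\begin{equation}\label{eq:PiU}
\Pi^+U(t_1,t)=e^{-it/2}\Pi^++\Ok\quad\text{as maps from }L^2\text{ to }C^3,
\end{equation}
so the linear term is $m[f^0]+\Ok$. It remains to compute the quadratic term.

\medskip
\textit{The quadratic term.} Since $f^0$ is smooth and the equation is smooth in every $C^{r+\beta}$, we may compute Taylor coefficients from the Eulerian form $f_t+vf_\alpha=u$, $\dot X=v\circ X$. Let subscripts denote the degree in $f^0$. Then $f_1=U(t,t_0)f^0$ and $v_1=(c+\cS)f_1$, and
\[
X_1(t_1)=\int_{t_0}^{t_1}v_1\,dt,\qquad f_2(t_1)=\int_{t_0}^{t_1}U(t_1,t)\big(\mathcal Q(f_1)-v_1\partial f_1\big)dt .
\]
Here $\mathcal Q(f)$ is the part of $u$ that is quadratic in $f$. It consists of $\frac12\cN(D^2V(f\nn,f\nn))$ and of terms coming from the expansion of $\Gamma$ in $\xi$. The latter are smooth multiples of $f^2$, $fLf$ and $f\cS f$, and $L$ applied to a smooth multiple of $f^2$. By \eqref{eq:second}, $\|\mathcal Q(f)\|_{1+\beta}\lesssim\|f\|_\beta\|f\|_{1+\beta}$, so its contribution is admissible.

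The quadratic term of $m[f]\circ X$ is $m[f_2]+X_1\partial m[f_1]$. The part in which $\partial$ falls on $E$ is admissible. By \eqref{eq:PiU}, what is left is $2\Re(E\mathcal I)$, where up to admissible terms
\[
\mathcal I=\int_{t_0}^{t_1}e^{-it/2}\Big(v_1\,\partial^2\Pi^+f_1-\Pi^+\partial(v_1\partial f_1)\Big)dt .
\]
We may replace $\Pi^+$ by $P_+$, because $\Pi$ maps $L^2$ to $C^3$ with norm $\lesssim\Lambda$. The bracket then becomes $B(v_1,f_1)$, where
\[
B(v,g)=v\,\partial^2P_+g-P_+\partial(vg_\alpha)=-[P_+,v]\partial g_\alpha-P_+(v_\alpha g_\alpha).
\]
For smooth $\chi$, estimate \eqref{eq:comm} gives
\begin{equation}\label{eq:B}
\|B(v,g)\|_0\lesssim\|v\|_{1+\beta}\|g\|_{1+\beta},\qquad
\|B(\chi v,g)-\chi B(v,g)\|_0\lesssim\|\chi\|_2\|v\|_\beta\|g\|_{1+\beta}.
\end{equation}
Let $\varphi=P_+f^0$. By \eqref{eq:U} and the first bound in \eqref{eq:B}, we may replace $f_1$ by $\varphi e^{it/2}+\bar\varphi e^{-it/2}$, and $v_1$ by $c$ times this function. Thus, up to admissible terms,
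\[
\mathcal I=B(c_1\varphi,\varphi)+B(c_{-1}\varphi,\bar\varphi)+B(c_{-1}\bar\varphi,\varphi)+B(c_{-3}\bar\varphi,\bar\varphi),\qquad c_j=\int_{t_0}^{t_1}c\,e^{ijt/2}dt .
\]

\textit{The resonance.} By \eqref{eq:phases}, the function $e^{i(py+qs)}e^{ijt/2}$ has time frequency $\frac12(q+j)+(p-2q)\Delta$. This vanishes for $(p,q)=(-2j,-j)$. For all other $|p|,|q|\le1/\kappa$ its modulus is at least $\Delta$. The remaining Fourier modes of $c$ add up to $\Ok$. Therefore, with errors measured in $C^2$,
\[
c_1=b\tau E+O(\kappa^{-2}),\qquad c_{-1}=b\tau\bar E+O(\kappa^{-2}),\qquad c_{-3}=O(\tau).
\]
Since $\varphi$ has positive frequencies,
\[
B(\varphi,\varphi)=-\varphi_\alpha^2,\qquad
B(\varphi,\bar\varphi)+B(\bar\varphi,\varphi)=\bar\varphi\varphi_{\alpha\alpha}-P_+\partial^2|\varphi|^2,\qquad
B(\bar\varphi,\bar\varphi)=0 .
\]
Twice the real part of the middle expression is $-2|\varphi_\alpha|^2$. Using both bounds in \eqref{eq:B}, we conclude that, up to admissible terms,
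\[
2\Re(E\mathcal I)=-b\tau\Big(2\Re\big(E^2\varphi_\alpha^2\big)+2|\varphi_\alpha|^2\Big)=-b\tau\big(2\Re(E\varphi_\alpha)\big)^2 .
\]
Finally $2\Re(E\varphi_\alpha)=m[f^0]+O(\Lambda\|f^0\|_{L^2})$, which gives \eqref{eq:Riccati}.
\end{proof}

The rest of the argument runs as follows. While a H\"older norm of the slope stays small, \eqref{eq:Riccati} drives the slope towards blow-up, and Proposition \ref{prop:L2} keeps the amplitude fixed. The H\"older norm must therefore reach a fixed power of $\kappa$ while the amplitude is a far higher power. This can only happen at a very small length scale.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $C_0$ as in Lemma \ref{lem:step}, large enough that $\Lambda\kappa^{C_0}\le\kappa$ for the factors $\Lambda$ in \eqref{eq:size}--\eqref{eq:flip} and for $\Lambda=\kappa^{-4}$. Let $C_1$ be a large absolute constant. Put
\[
Q=(k+2)C_1+\frac{13(C_0+k+1)}\gamma,\qquad a=\kappa^Q,\qquad N=2\lfloor\kappa^{-C_1}\rfloor,\qquad\beta=\frac\gamma{8Q}.
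\]
The exponents in $\Lambda$ are absolute. We can therefore choose $C_1$ so that $\Lambda N^{-1/2}\le\kappa$ for each of the finitely many factors $\Lambda$ below.

Let $\Omega_0$ be bounded by the graph of $f(\alpha,0)=a\cos N\alpha$. Since $aN^k\le\kappa$, this curve is $O(\kappa)$-close to the unit circle in $C^k$. It has the required polar form if we take $\kappa=\varepsilon/C$, with $C\ge1$ depending only on $k$.

Let $T$ be the supremum of the times $t\le1/a$ such that on $[0,t]$ the boundary is a graph and
\begin{equation}\label{eq:boot}
\|f\|_{1+\gamma/2}\le\kappa^{C_0},\qquad\|f\|_{L^2}\le4a .
\end{equation}
Both inequalities are strict at $t=0$. By Lemma \ref{lem:step} the boundary remains a graph beyond $T$, and by Theorem A both norms are continuous in time.

\medskip
\noindent\textbf{Claim.} We have $T\le3/(baN)$ and $\|f(T)\|_{1+\gamma/2}=\kappa^{C_0}$.
\medskip

Put $m_j=m[f(j\tau)]$ and $M_j=\|m_j\|_0$. The function $m_0$ is a sine wave of amplitude $aN$, so $M_0=-\min m_0=aN$. We show by induction that whenever $j\tau\le T$,
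\begin{equation}\label{eq:M}
M_{j+1}=-\min m_{j+1},\qquad\tfrac12b\tau M_j^2\le M_{j+1}-M_j\le\tfrac32b\tau M_j^2 .
\end{equation}
Assume that $M_j=-\min m_j\ge aN$. By \eqref{eq:equiv} and \eqref{eq:boot}, $\|m_j\|_{\gamma/2}\lesssim\kappa^{C_0}$. In particular $b\tau M_j\lesssim\kappa$. Interpolation gives
\[
\|m_j\|_\beta\lesssim M_j^{1-2\beta/\gamma}\le a^{-2\beta/\gamma}M_j=\kappa^{-1/4}M_j .
\]
By \eqref{eq:equiv} and \eqref{eq:GN}, at time $j\tau$,
\[
\|f\|_{1+\beta}\lesssim\kappa^{-1/4}M_j,\qquad\|f\|_\beta\lesssim\big(a\kappa^{-1/4}M_j\big)^{1/2}\le\kappa^{-1/8}N^{-1/2}M_j .
\]
The error in \eqref{eq:Riccati} is therefore $O(\kappa^{-5/2}M_j^2)$, which is less than $\frac12b\tau M_j^2$. The function $\sigma\mapsto\sigma-b\tau\sigma^2$ is increasing on $[-M_j,M_j]$. Hence $\max m_{j+1}\le M_j$, while $-\min m_{j+1}$ differs from $M_j+b\tau M_j^2$ by at most $\frac12b\tau M_j^2$. This proves \eqref{eq:M}.

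From \eqref{eq:M} we get $1/M_j-1/M_{j+1}\ge b\tau/3$. Summing over $j\tau\le T$ gives $T\le3/(baN)<1/a$. In the same way,
\[
\sum_{j\tau\le T}\tau M_j^{1/2}\lesssim\frac1b\sum_{j\tau\le T}\frac{M_{j+1}-M_j}{M_{j+1}^{3/2}}\lesssim\frac1{b\,(aN)^{1/2}} .
\]
For $t\le T$ in $[j\tau,(j+1)\tau]$, estimates \eqref{eq:size} and \eqref{eq:GN} give $\|f\|_0\lesssim\Lambda(aM_j)^{1/2}$. Since $\log(1/a)\lesssim\kappa^{-1}$, the function $\Theta$ of Proposition \ref{prop:L2} obeys a bound of the same form. Therefore
\[
aT+\int_0^T\Theta\,dt\lesssim\Lambda N^{-1/2},
\]
and Proposition \ref{prop:L2} yields $\|f(T)\|_{L^2}\le2a$. So equality must hold at time $T$ in the first condition of \eqref{eq:boot}. This proves the \textbf{Claim}.

\medskip
By \eqref{eq:GN}, $\|f(T)\|_1\lesssim a^{\gamma/4}\ll\kappa^{C_0}$. Hence there are points $\alpha_1$ and $\alpha_2=\alpha_1+l$, with $0<l\le\pi$, such that at time $T$
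\[
|f_\alpha(\alpha_2)-f_\alpha(\alpha_1)|\ge\tfrac12\kappa^{C_0}l^{\gamma/2}.
\]
The left side is $O(a^{\gamma/4})$, so the choice of $Q$ forces $l\le a^{1/3}$.

The tangent angle of the boundary is $\arg(\Gamma_\alpha+f_\alpha\Gamma_\xi)$. It is a smooth function of $(\alpha,f,f_\alpha)$, and its derivative in $f_\alpha$ is close to $-1$. The variation of $(\alpha,f)$ between the two points changes it by $O(l)$, which is much less than $\kappa^{C_0}l^{\gamma/2}$. The arc between the two points has length comparable to $l$. Along it, the tangent angle thus changes with the sign opposite to that of $f_\alpha(\alpha_2)-f_\alpha(\alpha_1)$, by an amount
\[
\gtrsim\kappa^{C_0}l^{\gamma/2}\ge\kappa^{C_0}a^{-\gamma/6}\,l^\gamma\ge\kappa^{-k-1}l^\gamma .
\]
This gives one of the arcs $I_\pm$.

For the other, apply \eqref{eq:flip} at $t_0=T$ with H\"older exponent $\gamma/2$. Its right side is $O(\kappa^{C_0+1})$. So at time $T+2\pi$, the increment of $f_\alpha$ between $X(\alpha_1)$ and $X(\alpha_2)$ has the opposite sign and comparable size. By \eqref{eq:size}, the distance between these points is still comparable to $l$. The same argument gives the second arc. Both times are at most $\kappa^{-Q}+2\pi$, so we may take $K=Q+1$.
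\end{proof}

\end{document}
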